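\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}

\title[On the viscosity-dispersion limit for (KdVB) and (KPB)]
{On the sharp vanishing viscosity-dispersion limit for the KdV-Burgers and Kadomtsev-Petviashvili-Burgers equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the solutions of the Korteweg-de Vries-Burgers equation $u_t+uu_x+\delta u_{xxx}=\nu u_{xx}$ converge to the entropy solution of the Burgers equation as soon as $\nu\to0$ and $\delta/\nu\to0$. This holds for all data in $L^2(\R)$, with an algebraic rate. The condition $\delta=o(\nu)$ is sharp, and it replaces the condition $\delta=O(\nu^2)$ of earlier works. We obtain the same threshold for the Kadomtsev-Petviashvili-Burgers equations when the transverse coupling is exponentially small.
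\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the competition between dispersion and dissipation in the Kadomtsev-Petviashvili-Burgers (KPB) equation
\begin{equation}\label{KPB}
\left\{\begin{array}{l}
\left(u_t+uu_x+\delta u_{xxx}-\nu u_{xx}\right)_x-\sigma u_{yy}=0,\\
u(0,x,y)=\varphi(x,y).
\end{array}\right.
\end{equation}
Here $u$ is real-valued and $\nu,\delta>0$. This is the KPBI equation if $\sigma>0$ and the KPBII equation if $\sigma<0$. It describes long waves which travel mainly in one direction in a dispersive and viscous medium, such as a saturated ferromagnet \cite{Leblond}. Its plane waves solve the Korteweg-de Vries-Burgers (KdVB) equation
\begin{equation}\label{KdVB}
u_t+uu_x+\delta u_{xxx}=\nu u_{xx},\qquad u(0,x)=\varphi(x).
\end{equation}

For fixed coefficients the Cauchy problem is well understood. Molinet and Ribaud \cite{MoRi,MoRi2} solved both equations in Bourgain spaces. Global well-posedness in $H^{s,0}(\R^2)$, $s>-\frac12$, is due to Kojok \cite{Kojok} for KPBII and to Darwich \cite{Darwich} for KPBI. Guo and Wang \cite{GuoWang} treated the limit $\nu\to0$ in \eqref{KdVB} with $\delta$ fixed. These results do not cover very long waves, for which both coefficients are small. The question is then which of the two effects governs the limit. More precisely, one asks when the solutions converge to the entropy solution of the Burgers equation
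\begin{equation}\label{Burgers}
u_t+uu_x=0.
\end{equation}

Hopf \cite{Hopf} proved that they do when $\delta=0$. Lax and Levermore \cite{LaLe} showed that when $\nu=0$ the solutions oscillate after the breaking time, and that their weak limit does not solve \eqref{Burgers}. In 1982 Schonbek \cite{Schonbek} obtained convergence to a weak solution of \eqref{Burgers} for $\delta=O(\nu^2)$, and to the entropy solution under a stronger smallness condition on $\delta$. Her method has been extended in many directions, see for instance \cite{HwTz,KoLe}, always with $\delta=O(\nu^2)$. The uniqueness theorems of Panov \cite{Panov} and of De Lellis, Otto and Westdickenberg \cite{DOW} can be used to identify the limit in that whole range.

When $\delta\gg\nu^2$, the shock profiles of \eqref{KdVB} carry a long train of oscillations of size one \cite{BoSc}. Their wavelength is $\sqrt\delta$ and they fill a region of width $\delta/\nu$. Perthame and Ryzhik \cite{PeRy} proved that these particular solutions still converge strongly to the entropic shock when $\delta/\nu\to0$. This suggests that $\delta=o(\nu)$ is the right condition for the Cauchy problem as well. To our knowledge, the question had remained open in the whole range $\nu^2\ll\delta\ll\nu$.

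In this paper we settle it. The solutions of \eqref{KdVB} converge to the entropy solution for every datum in $L^2(\R)$ if $\nu+\delta/\nu\to0$. For every nonzero datum in $H^2(\R)$ this condition on $\delta/\nu$ is also necessary, even for weak convergence. We then carry the result over to nearly plane waves of \eqref{KPB}.

The obstruction in the classical approach is easy to locate. A general entropy $\eta(u)$ produces the term $\delta\eta''(u)u_xu_{xx}$, whose size is $\sqrt\delta/\nu$. We therefore work with the single entropy $u^2/2$, for which this term is an exact derivative, and we use two ingredients.

The first one is the $H^2$ invariant of the KdV equation \cite{MGK}. The idea of deriving an $L^4$ bound from the higher KdV invariants goes back to \cite{Schonbek}. The point for us is that this invariant and its viscous dissipation are both coercive, with no relation between $\nu$ and $\delta$. The second ingredient is a relative entropy, weighted by a difference of potentials. It is a quantitative version, at the level of \eqref{KdVB}, of the viscosity solution argument of \cite{DOW}.

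The plan is the following. Section \ref{Not} contains the notations and the statements. In Section \ref{Apriori} we establish the a priori estimates. In Section \ref{Comp} we compare the potential of the solution with Hopf's formula. Section \ref{Proof1} gives the proof of convergence, and Section \ref{Proof2} shows that the condition $\delta=o(\nu)$ is optimal. The two-dimensional equations are treated in Section \ref{Proof3}.

\section{Notations and main results}\label{Not}

All functions are real-valued. The norm of $L^p(\R_x)$ is written $\|\cdot\|_p$, and a single integral with no indication is taken over $x\in\R$. We set $H^\infty=\bigcap_kH^k$ and $w_+=\max(w,0)$. The notation $A\lesssim B$ means that $A\le cB$ for an absolute constant $c$, and $A\sim B$ means $A\lesssim B\lesssim A$. The letter $C$ is kept for constants which depend on other quantities, but never on $\nu$, $\delta$, $\sigma$.

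We use two well-posedness results. They are published for unit coefficients, and the general case follows by scaling.
\begin{itemize}
\item[(W1)] \cite{MoRi2} For $k\ge0$ and $\varphi\in H^k(\R)$, equation \eqref{KdVB} has a global solution $u\in C([0,\infty);H^k)\cap C((0,\infty);H^\infty)$, unique in a Bourgain space. The map $\varphi\mapsto u$ is $C^\infty$ from $H^k$ to $C([0,T];H^k)$.
\item[(W2)] \cite{MoRi,Kojok,Darwich} For $\sigma\ne0$ and $\varphi\in H^\infty(\R^2)$, the Duhamel formulation of \eqref{KPB} has a global solution $u\in C([0,\infty);H^\infty(\R^2))$, unique in a Bourgain space.
\end{itemize}

Let $u$ solve \eqref{KdVB}, with $\|\varphi\|_2\le m$, and put
\[
F=\nu u_x-\delta u_{xx}.
\]
For $t>0$ we have the two balance laws
\begin{align}
u_t+\Big(\frac{u^2}2-F\Big)_x&=0,\label{law1}\\
\Big(\frac{u^2}2\Big)_t+\Big(\frac{u^3}3-uF-\frac\delta2u_x^2\Big)_x&=-\nu u_x^2.\label{law2}
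\end{align}
In particular
\begin{equation}\label{mass}
\|u(t)\|_2^2+2\nu\int_0^t\|u_x\|_2^2\,dt'=\|\varphi\|_2^2\le m^2 .
\end{equation}
By \eqref{law1}, there is a unique continuous function $h$ on $[0,\infty)\times\R$, smooth for $t>0$, such that
\begin{equation}\label{pot}
h_x=u,\qquad h_t+\frac{u^2}2=F,\qquad h(0,x)=h_0(x):=\int_0^x\varphi .
\end{equation}
We call $h$ the potential of $u$. From \eqref{mass},
\begin{equation}\label{holder}
|h(t,x)-h(t,x')|\le m|x-x'|^{1/2}.
\end{equation}

\begin{definition}
For $\varphi\in L^2(\R)$, the entropy solution of \eqref{Burgers} with datum $\varphi$ is $\bar u=\bar h_x$, where $\bar h(0,\cdot)=h_0$ and
\begin{equation}\label{Hopf}
\bar h(t,x)=\min_{\xi\in\R}\Big(h_0(\xi)+\frac{(x-\xi)^2}{2t}\Big),\qquad t>0 .
\end{equation}
\end{definition}

We recall some classical facts \cite{Hopf,Dafermos}. The function $\bar h$ is continuous for $t\ge0$ and locally Lipschitz for $t>0$, and $\bar h_t+\bar u^2/2=0$ almost everywhere. For $t>0$ the function $\bar u$ is locally bounded, locally of bounded variation, and continuous in time with values in $L^2_{loc}$. It satisfies Oleinik's inequality $\bar u_x\le1/t$. For bounded $\varphi$ it is the Kruzhkov solution.

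Our main result is the following.

\begin{theorem}\label{Th1}
Let $m,T>0$. Assume that $\|\varphi\|_2\le m$ and that
\[
\eps:=\nu+\frac\delta\nu\le1 .
\]
Then the solution $u$ of \eqref{KdVB} and its potential $h$ satisfy
\begin{equation}\label{rate}
\sup_{[0,T]\times\R}|h-\bar h|\le C(m,T)\,\eps^{1/5},\qquad
\|u-\bar u\|_{L^2(K)}\le C(m,T,K)\,\eps^{1/10}
\end{equation}
for every compact set $K\subset(0,T)\times\R$. Moreover, for each fixed $\varphi\in L^2(\R)$,
\[
u\longrightarrow\bar u\quad\text{in }C([0,T];L^2(\R))\quad\text{as }\eps\to0 .
\]
\end{theorem}

\begin{rem}
The datum is not regularized, and the estimates \eqref{rate} are uniform on the balls of $L^2$. We do not claim that the exponents are optimal. Negative values of $\delta$ are covered by the symmetry $u(t,x)\mapsto-u(t,-x)$.
\end{rem}

\begin{theorem}\label{Th2}
Let $\varphi\in H^2(\R)$, $\varphi\neq0$, and let $T$ be larger than the breaking time $T_*=1/\sup(-\varphi')$. Let $u_n$ be the solution of \eqref{KdVB} with coefficients $\nu_n\to0$ and $\delta_n\to0$. Then:
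\begin{itemize}
\item[(i)] $u_n\to\bar u$ in $\mathcal D'((0,T)\times\R)$ if and only if $\delta_n/\nu_n\to0$;
\item[(ii)] $\|u_n(T)\|_2\to\|\varphi\|_2$ if and only if $\delta_n/\nu_n\to\infty$.
\end{itemize}
\end{theorem}

\begin{rem}
There are thus exactly three regimes. For $\delta\ll\nu$ the limit is the entropy solution. For $\delta\sim\nu$ a fixed amount of energy is still dissipated, but the limit is not the entropy solution. For $\delta\gg\nu$ the dissipation disappears. We do not identify the limit in the last two regimes.
\end{rem}

\begin{theorem}\label{Th3}
Let $\varphi=g_x\ne0$ with $g\in H^\infty(\R^2)$. For each $y$, let $\bar u(\cdot,\cdot,y)$ be the entropy solution with datum $\varphi(\cdot,y)$. Let $u_n$ be the solution of \eqref{KPB} with coefficients
\[
\nu_n\to0,\qquad\delta_n\to0,\qquad0<|\sigma_n|\le\exp(-\nu_n^{-2}),
\]
and let $T>1/\sup(-\varphi_x)$. Then $u_n\to\bar u$ in $C([0,T];L^2(\R^2))$ if and only if $\delta_n/\nu_n\to0$.
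\end{theorem}

\begin{rem}
Theorem \ref{Th3} is deduced from the one-dimensional results by a perturbation argument. The limit for a stronger transverse coupling remains open.
\end{rem}

\begin{rem}
Take unit coefficients in \eqref{KdVB} and the datum $A\varphi(x/L)$. After rescaling, $\nu=(AL)^{-1}$ and $\delta=(AL^2)^{-1}$. The condition $\delta=O(\nu^2)$ says that the amplitude $A$ is bounded, whereas $\delta=o(\nu)$ only says that $L\to\infty$. Thus Theorem \ref{Th1} describes long waves of arbitrarily large amplitude.
\end{rem}

The proof of Theorem \ref{Th1} has two steps.

\noindent\textbf{Step 1:} We show that the viscous and dispersive fluxes in \eqref{law1} and \eqref{law2} tend to zero strongly, in $L^2$ and in $L^{4/3}$, after a short initial layer.

\noindent\textbf{Step 2:} We show that these bounds force $h$ to be close to $\bar h$. No compactness argument is needed here.

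\section{A priori estimates}\label{Apriori}

In this section $\nu,\delta>0$ are arbitrary, and $u$ solves \eqref{KdVB} with $\|\varphi\|_2\le m$.

\subsection{A monotone functional}
For $f\in H^\infty(\R)$ we define
\begin{align*}
E(f)&=\int\Big(\frac14f^4-3\delta ff_x^2+\frac95\delta^2f_{xx}^2\Big),\\
D(f)&=\int\Big(3(ff_x+\delta f_{xxx})^2+\frac35\delta^2f_{xxx}^2\Big).
\end{align*}

\begin{proposition}\label{Mono}
We have
\begin{equation}\label{coer}
E(f)\sim\|f\|_4^4+\delta^2\|f_{xx}\|_2^2,\qquad D(f)\sim\|ff_x\|_2^2+\delta^2\|f_{xxx}\|_2^2,
\end{equation}
and, for $t>0$,
\begin{equation}\label{mono}
\frac d{dt}E(u(t))=-\nu D(u(t)).
\end{equation}
\end{proposition}

\begin{proof}
The gradient of $E$ is
\[
E'(f)=f^3+3\delta f_x^2+6\delta ff_{xx}+\tfrac{18}5\delta^2f_{xxxx}.
\]
Expand $\int E'(f)(ff_x+\delta f_{xxx})$ in powers of $\delta$. The terms of order $0$ and $3$ are integrals of exact derivatives. After integration by parts, the terms of order $1$ and $2$ are
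\[
(3+3-6)\,\delta\int ff_x^3\qquad\text{and}\qquad(-6-3+9)\,\delta^2\int f_xf_{xx}^2 .
\]
So this integral vanishes, which is the classical conservation of $E$ by the KdV flow. Next, $\int f_x^2f_{xx}=0$ and $\int ff_{xx}^2=-\int ff_xf_{xxx}$. Hence
\begin{equation}\label{heat}
\int E'(f)f_{xx}=-\int\Big(3(ff_x)^2+6\delta ff_xf_{xxx}+\frac{18}5\delta^2f_{xxx}^2\Big)=-D(f),
\end{equation}
and \eqref{mono} follows.

The quadratic form $3(a+b)^2+\frac35b^2$ is positive definite, which gives the second part of \eqref{coer}. The first part is not a pointwise inequality, and we obtain it from the heat flow. Let $f^\tau=e^{\tau\partial_x^2}f$. Since $f^\tau\to0$ in $H^2$ as $\tau\to\infty$, identity \eqref{heat} gives
\[
E(f)=\int_0^\infty D(f^\tau)\,d\tau .
\]
In the same way,
\[
\|f\|_4^4+\delta^2\|f_{xx}\|_2^2=\int_0^\infty\Big(12\|f^\tau f^\tau_x\|_2^2+2\delta^2\|f^\tau_{xxx}\|_2^2\Big)d\tau .
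\]
The two integrands are comparable.
\end{proof}

By density, the first part of \eqref{coer} holds for $f\in H^2$. From now on we write $E(t)$ and $D(t)$ for $E(u(t))$ and $D(u(t))$.

\subsection{Estimate for the fluxes}
Note that $\|F\|_2^2=\nu^2\|u_x\|_2^2+\delta^2\|u_{xx}\|_2^2$. We measure the fluxes by
\[
\cR(t)=\|F(t)\|_2^2+\|\delta u_x^2(t)\|_{4/3}^{4/3}.
\]

\begin{proposition}\label{Flux}
Let $0<s<t$ and $d=2\nu\int_s^t\|u_x\|_2^2\,dt'$, so that $d\le m^2$. Then
\begin{equation}\label{flux}
\int_s^t\cR\,dt'\lesssim\nu d+\frac\delta\nu\,d^{1/2}E(s)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\|u_{xx}\|_2^2\le\|u_x\|_2\|u_{xxx}\|_2$, and
\[
\int|u_x|^3=-2\int u|u_x|u_{xx}\le2\|uu_x\|_2\|u_{xx}\|_2 .
\]
By H\"older's inequality,
\[
\int|u_x|^{8/3}\le\Big(\int|u_x|^3\Big)^{2/3}\Big(\int u_x^2\Big)^{1/3}
\lesssim\|u_x\|_2\,\|uu_x\|_2^{2/3}\,\|u_{xxx}\|_2^{1/3}.
\]
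In view of \eqref{coer}, these inequalities give
\[
\cR\lesssim\nu^2\|u_x\|_2^2+\delta\|u_x\|_2\,D^{1/2}.
\]
Since $E\ge0$, \eqref{mono} gives $\nu\int_s^tD\,dt'\le E(s)$. We conclude by the Cauchy-Schwarz inequality in time.
\end{proof}

\subsection{A smoothing estimate}
To reach data in $L^2$, we need to bound $E(t)$ in terms of $m$ only. We use an interaction functional of the kind found in \cite{Tartar,GoPe}.

\begin{proposition}\label{Smooth}
For every $t>0$,
\begin{equation}\label{smooth}
E(t)\lesssim\Lambda(t):=\frac{m^{10/3}}{t^{2/3}}+\frac{\nu m^2}t+\Big(\frac{\delta m}{\nu t}\Big)^2 .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\varphi\in H^\infty$. Indeed, the general case follows by starting from a time $t_0>0$ and letting $t_0\to0$.

For $r>0$, let $A$ be the convolution with $r^{-1}\mathbf 1_{[0,r]}$, and let $b$ be the convolution of $u$ with $(1-x/r)\mathbf 1_{[0,r]}$. Then
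\[
b_x=(1-A)u,\qquad b_t=-(1-A)\Big(\frac{u^2}2-F\Big),
\]
and $\|b\|_\infty\le r^{1/2}m$, $\|Au\|_4^4\le m^4/r$. Using \eqref{law2}, we find
\begin{align*}
\frac d{dt}\int\frac{bu^2}2={}&\frac1{12}\int u^4+\frac14\int u^2A(u^2)-\frac13\int u^3Au-\nu\int bu_x^2\\
&+\frac12\int u^2(1-A)F-\int\Big(uF+\frac\delta2u_x^2\Big)(1-A)u .
\end{align*}
The second term on the right is nonnegative. Since $A$ is a contraction on every $L^p$, the second line is $O(\|u\|_4^2\|F\|_2+\|u\|_4\|\delta u_x^2\|_{4/3})$. By Young's inequality, for an absolute constant $c$,
\[
\frac1{24}\|u\|_4^4\le\frac d{dt}\int\frac{bu^2}2+r^{1/2}m\,\nu\|u_x\|_2^2+c\Big(\frac{m^4}r+\cR\Big).
\]
We integrate over $[t/2,t]$, use \eqref{mass}, and choose $r=(mt)^{2/3}$. This gives
\[
\int_{t/2}^t\|u\|_4^4\,dt'\lesssim m^{10/3}t^{1/3}+\int_{t/2}^t\cR\,dt' .
\]
Now $E$ is nonincreasing and $E\lesssim\|u\|_4^4+\cR$. So \eqref{flux} yields
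\[
tE(t)\lesssim m^{10/3}t^{1/3}+\nu m^2+\frac{\delta m}\nu E(t/2)^{1/2}.
\]
Hence $E(t)\lesssim\Lambda(t)+\Lambda(t)^{1/2}E(t/2)^{1/2}$.

For any $T>0$, the number $N=\sup_{0<t\le T}E(t)/\Lambda(t)$ is finite, because $E(0)<\infty$. As $\Lambda(t/2)\le4\Lambda(t)$, we obtain $N\lesssim1+N^{1/2}$. Therefore $N\lesssim1$.
\end{proof}

\section{Comparison estimates}\label{Comp}

In this section $u$ solves \eqref{KdVB} with $\|\varphi\|_2\le m$, and $\eps$ is any number such that
\begin{equation}\label{hyp}
\nu\le\eps\le1,\qquad\delta\le\eps^2 .
\end{equation}
The upper bound for $h$ only uses the convexity of the flux.

\begin{lemma}\label{Upper}
If $\tau\ge\eps$ and $|t-t'|\le\tau$, then
\begin{equation}\label{time}
|h(t,x)-h(t',x)|\le C(m)\,\tau^{1/3}.
\end{equation}
Moreover, $h\le\bar h+C(m,T)\,\eps^{1/4}$ on $[0,T]\times\R$.
\end{lemma}

\begin{proof}
Let $\rho_r$ be a smooth, compactly supported, nonnegative mollifier at scale $r$ in $x$, and put $h^r=\rho_r*h$. By \eqref{holder} and \eqref{mass},
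\[
|h-h^r|\le Cr^{1/2},\qquad\rho_r*u^2\le\frac Cr,\qquad|\rho_r*F|\le C\Big(\frac\eps{r^{3/2}}+\frac{\eps^2}{r^{5/2}}\Big).
\]
The last two bounds control $h^r_t$, by \eqref{pot}. Taking $r=\tau^{2/3}$, we see that the left side of \eqref{time} is at most $C(\tau^{1/3}+\eps+\eps^2\tau^{-2/3})\le C\tau^{1/3}$.

Now take $r=\eps^{1/2}$. Jensen's inequality gives
\[
h^r_t+\tfrac12(h^r_x)^2\le\rho_r*F\le C\eps^{1/4}.
\]
Thus $h^r_t+ah^r_x\le\frac12a^2+C\eps^{1/4}$ for every $a\in\R$. We integrate along the segment from $(0,\xi)$ to $(t,x)$ and obtain
\[
h(t,x)\le h_0(\xi)+\frac{(x-\xi)^2}{2t}+C(1+t)\eps^{1/4}.
\]
It remains to minimize in $\xi$.
\end{proof}

The lower bound is the place where the sign of the dissipation in \eqref{law2} selects the entropy solution.

\begin{proposition}\label{Lower}
Let $s=\eps^{3/5}$. Assume \eqref{hyp} and, in case $T>s$,
\begin{equation}\label{hypR}
\int_s^T\cR\,dt\le C_0\,\eps s^{-1/3}.
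\end{equation}
Then $h\ge\bar h-C(m,T,C_0)\,\eps^{1/5}$ on $[0,T]\times\R$.
\end{proposition}

\begin{proof}
Note that $\eps\le s\le1$ and $s^{1/3}=\eps^{1/5}$. Fix $(t_1,x_1)\in[0,T]\times\R$. If $t_1\le2s$, the claim follows from \eqref{time} and $\bar h\le h_0$. We therefore assume $t_1>2s$ and put $t_2=t_1-s$.

\medskip
\noindent\textbf{The comparison function.} For $s\le t\le t_2$ let $\theta=t_1-t\in[s,T]$ and
\[
\zeta(t,x)=c-\frac{(x-x_1)^2}{2\theta},\qquad c=\min_{\xi\in\R}\Big(h(s,\xi)+\frac{(x_1-\xi)^2}{2(t_1-s)}\Big).
\]
By \eqref{time} and \eqref{Hopf},
\begin{equation}\label{cbound}
c\ge\bar h(t_1,x_1)-Cs^{1/3}.
\end{equation}
The function $p=\zeta_x$ satisfies $\zeta_t+p^2/2=0$ and $p_x=-1/\theta$. We set
\[
w=\zeta-h,\qquad e=u-p=-w_x,\qquad\Omega(t)=\{x:\ w(t,x)>0\}.
\]
The choice of $c$ ensures that $\Omega(s)$ is empty. Moreover $c\le h(s,x_1)\le h(t,x_1)+C$, by \eqref{time}. Together with \eqref{holder}, this shows that $\Omega(t)\subset[x_1-C,x_1+C]$.

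From \eqref{pot} we get
\begin{equation}\label{eqw}
w_t+pw_x=\frac{e^2}2-F .
\end{equation}
Differentiating in $x$ gives $e_t+(e^2/2+pe-F)_x=0$. We multiply by $e$ and use
\[
e_xF=\nu u_x^2-\frac\delta2(u_x^2)_x+\frac F\theta .
\]
The result is
\begin{equation}\label{eqe}
\Big(\frac{e^2}2\Big)_t+\Big(\frac{e^3}3+\frac{pe^2}2-eF-\frac\delta2u_x^2\Big)_x=\frac{e^2}{2\theta}-\nu u_x^2-\frac F\theta .
\end{equation}

\medskip
\noindent\textbf{The weighted relative entropy.} Define
\[
J(t)=\frac12\int w_+\,e^2 .
\]
The weight $w_+$ is Lipschitz and compactly supported in $x$, and $J(s)=0$. By \eqref{eqw}, \eqref{eqe} and $w_x=-e$, we have for almost every $t$
\[
J'=\int_{\Omega(t)}\Big(-\frac{e^4}{12}+\frac{e^2F}2+\frac\delta2\,e\,u_x^2\Big)+\frac J\theta-\nu\int w_+u_x^2-\frac1\theta\int w_+F .
\]
The viscous term $-\nu\int w_+u_x^2$ is nonpositive, and we drop it. In the last term we write
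\[
\int w_+F=\int_{\Omega(t)}e\,(\nu u-\delta u_x).
\]
The three error terms are then absorbed into $-e^4/12$ by Young's inequality. Since $|\Omega(t)|\le C$ and $\theta'=-1$, we arrive at
\begin{equation}\label{gron}
(\theta J)'\le C\theta\,\cR+C\theta^{-1/3}\|\nu u-\delta u_x\|_2^{4/3}.
\end{equation}
We have $\delta^2\|u_x\|_2^2\le\delta^2m\|u_{xx}\|_2\le\eps^2m\,\cR^{1/2}$. Also, the right side of \eqref{hypR} is at most $C_0$. Hence
\[
\int_s^T\|\nu u-\delta u_x\|_2^2\,dt\le C\eps^2 .
\]
Integrating \eqref{gron} over $[s,t_2]$ now gives $sJ(t_2)\le C\eps s^{-1/3}$. As $\eps=s^{5/3}$, this means that
\begin{equation}\label{Jbound}
J(t_2)\le Cs^{1/3}.
\end{equation}

\medskip
\noindent\textbf{Conclusion.} Let $W=w(t_2,x_1)=c-h(t_2,x_1)$. We claim that $W\le Cs^{1/3}$. We may assume $W\ge s^{1/3}$. If $x\in\Omega(t_2)$, then by \eqref{holder}
\[
\frac{(x-x_1)^2}{2s}<W+m|x-x_1|^{1/2}.
\]
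So $|\Omega(t_2)|\le C\big((sW)^{1/2}+s^{2/3}\big)\le C(sW)^{1/2}$. On the other hand, at time $t_2$,
\[
W^{3/2}\le\frac32\int w_+^{1/2}|w_x|\lesssim J(t_2)^{1/2}\,|\Omega(t_2)|^{1/2}.
\]
With \eqref{Jbound} we get $W^3\le Cs^{5/6}W^{1/2}$, which proves the claim. Finally, by \eqref{time} and \eqref{cbound},
\[
h(t_1,x_1)\ge c-W-Cs^{1/3}\ge\bar h(t_1,x_1)-Cs^{1/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{Th1}}\label{Proof1}

\subsection{Rate of convergence}
The number $\eps=\nu+\delta/\nu$ satisfies \eqref{hyp}. Let $s=\eps^{3/5}$. Since $\eps\le s\le1$, Proposition \ref{Smooth} gives $E(s)\le Cs^{-2/3}$. Then Proposition \ref{Flux} gives \eqref{hypR} with $C_0=C_0(m)$. The first estimate in \eqref{rate} follows from Lemma \ref{Upper} and Proposition \ref{Lower}.

Letting $\eps\to0$ and using \eqref{mass}, we see that $u(t)\rightharpoonup\bar u(t)$ in $L^2$, and that $\|\bar u(t)\|_2\le\|\varphi\|_2$.

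For the second estimate, let $z=\bar h-h$. Almost everywhere,
\[
z_t+\bar uz_x=\frac12(u-\bar u)^2-F .
\]
Take $\chi\in C_c^\infty((0,T)\times\R)$ with $\chi\ge\mathbf 1_K$. Then
\[
\frac12\iint\chi(u-\bar u)^2=-\iint z\,\big(\chi_t+\partial_x(\chi\bar u)\big)-\iint u\,(\nu\chi_x+\delta\chi_{xx}).
\]
By Oleinik's inequality, $\int\chi|\bar u_x|\le\frac2t\int\chi+\int\chi_x\bar u$. So $\partial_x(\chi\bar u)$ is a measure whose mass is bounded in terms of $m$ and $\chi$. The right side above is therefore at most $C\eps^{1/5}$, and \eqref{rate} is proved.

\subsection{Convergence in $C([0,T];L^2)$}
Fix $\varphi$ and let $m=\|\varphi\|_2$. Consider solutions $u_n$ with $\eps_n\to0$, and times $t_n\to t$ in $[0,T]$. It suffices to prove that $u_n(t_n)\to\bar u(t)$ in $L^2$ for all such sequences. Weak convergence follows from \eqref{rate} and \eqref{mass}. It remains to show that
\begin{equation}\label{limsup}
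\limsup_n\|u_n(t_n)\|_2\le\|\bar u(t)\|_2 .
\end{equation}
For $t=0$ this follows from \eqref{mass}. So let $t>0$, and fix $s\in(0,t)$.

Let $\chi_R(x)=\chi(x/R)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[-1,1]$ and $\chi=1$ outside $[-2,2]$. By Propositions \ref{Mono}, \ref{Flux} and \ref{Smooth}, the flux in \eqref{law2} is bounded in $L^1([s,T]\times\R)$ by a constant $C_s$ independent of $n$. Here we use $\|u\|_3^3\le m\|u\|_4^2$ and $\delta\|u_x\|_2^2\le m\delta\|u_{xx}\|_2$. Hence, for $s\le t'\le T$,
\[
\int\chi_Ru_n^2(t')\le\int\chi_Ru_n^2(s)+\frac{C_s}R\le m^2-\int(1-\chi_R)u_n^2(s)+\frac{C_s}R .
\]
Let $\tau>0$ satisfy $t-2\tau>s$. For large $n$, the number $\|u_n(t_n)\|_2^2$ is at most the mean value of $\|u_n\|_2^2$ over $[t-2\tau,t-\tau]$. We use the second estimate in \eqref{rate} on this interval, and weak lower semicontinuity at time $s$. This gives
\[
\limsup_n\|u_n(t_n)\|_2^2\le\frac1\tau\int_{t-2\tau}^{t-\tau}\int_{|x|\le2R}\bar u^2+m^2-\int(1-\chi_R)\bar u^2(s)+\frac{C_s}R .
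\]
Letting $\tau\to0$ and then $R\to\infty$, we bound the left side by $\|\bar u(t)\|_2^2+m^2-\|\bar u(s)\|_2^2$. Finally $\bar u(s)\rightharpoonup\varphi$ as $s\to0$, so $\|\bar u(s)\|_2\to m$. This proves \eqref{limsup}. \hfill$\Box$

\section{Proof of Theorem \ref{Th2}}\label{Proof2}

Let $Q=(0,T)\times\R$ and $m=\|\varphi\|_2$. We may assume $\nu_n,\delta_n\le1$. Since $\varphi\in H^2$, Proposition \ref{Mono} gives
\begin{equation}\label{unif}
\sup_{n}\,\sup_{t\ge0}\big(\|u_n(t)\|_4+\delta_n\|\partial_x^2u_n(t)\|_2\big)\le C(\varphi).
\end{equation}
Both parts of the theorem rest on the following lemma, which applies to any subsequence.

\begin{lemma}\label{Diss}
Assume that $u_n\to\bar u$ in $\mathcal D'(Q)$. Then $\delta_n(\partial_xu_n)^2$ tends to zero in $L^1_{loc}(Q)$, but $\nu_n(\partial_xu_n)^2$ does not.
\end{lemma}

\begin{proof}
By \eqref{unif} and \eqref{mass}, the sequences $\delta_n\partial_x^2u_n$ and $F_n$ are bounded in $L^2(Q)$. They tend to zero as distributions, hence weakly in $L^2(Q)$.

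Let $\Theta$ be a weak limit point of $u_n^2$ in $L^2(Q)$. By \eqref{law1}, $\bar u_t+\frac12\Theta_x=0$. So the function $\Theta-\bar u^2\in L^2(Q)$ does not depend on $x$, and it must vanish. It follows that $u_n\to\bar u$ in $L^2_{loc}(Q)$. By \eqref{unif}, the convergence also holds in $L^3_{loc}(Q)$. For $\chi\in C_c^\infty(Q)$ we deduce that
\[
\delta_n\iint\chi(\partial_xu_n)^2=-\iint\chi u_n\,\delta_n\partial_x^2u_n+\frac{\delta_n}2\iint\chi_{xx}u_n^2\longrightarrow0 .
\]
This is the first assertion.

Suppose now that $\nu_n(\partial_xu_n)^2\to0$ in $L^1_{loc}(Q)$. Passing to the limit in \eqref{law2}, we get
\[
\Big(\frac{\bar u^2}2\Big)_t+\Big(\frac{\bar u^3}3\Big)_x=0\qquad\text{in }Q .
\]
By the chain rule for functions of bounded variation \cite{Dafermos}, the left side is the measure $-\frac1{12}|\bar u_--\bar u_+|^3\,dt$ carried by the shock curves. Hence $\bar u(t,\cdot)$ is continuous for almost every $t\in(0,T)$.

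Choose such a time $t>T_*$. The minimizer in \eqref{Hopf} is $\xi(x)=x-t\bar u(t,x)$. It is a continuous nondecreasing map from $\R$ onto $\R$, and it satisfies $x=\xi(x)+t\varphi(\xi(x))$. So $\xi\mapsto\xi+t\varphi(\xi)$ is increasing, and $1+t\varphi'\ge0$. This contradicts $t>T_*$.
\end{proof}

\noindent\textbf{Proof of (i).} If $\delta_n/\nu_n\to0$, we apply Theorem \ref{Th1}. Otherwise $\nu_n\le C\delta_n$ along a subsequence, and Lemma \ref{Diss} shows that this subsequence cannot converge to $\bar u$.

\medskip
\noindent\textbf{Proof of (ii).} Let
\[
d_n=m^2-\|u_n(T)\|_2^2=2\nu_n\int_0^T\|\partial_xu_n\|_2^2\,dt .
\]
By \eqref{unif}, $\delta_n\|\partial_xu_n\|_2^2\le m\delta_n\|\partial_x^2u_n\|_2\le C$. So $d_n\le CT\nu_n/\delta_n$, which tends to zero if $\delta_n/\nu_n\to\infty$.

Conversely, suppose that $d_n\to0$ while $\delta_n/\nu_n$ stays bounded along a subsequence. By \eqref{flux} and \eqref{unif}, $\int_0^T\cR_n\,dt\to0$ along this subsequence. For large $n$, the number
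\[
\eps_n=\nu_n+\sqrt{\delta_n}+\int_0^T\cR_n\,dt
\]
satisfies \eqref{hyp}, and \eqref{hypR} with $C_0=1$. By Lemma \ref{Upper} and Proposition \ref{Lower}, $h_n\to\bar h$ uniformly on $Q$. Thus $u_n\to\bar u$ in $\mathcal D'(Q)$. Lemma \ref{Diss} then contradicts $d_n\to0$. \hfill$\Box$

\section{Proof of Theorem \ref{Th3}}\label{Proof3}

Let $\nu,\delta\le1$, and let $u$ be the solution of \eqref{KPB}. For each $y$, let $U(\cdot,\cdot,y)$ be the solution of \eqref{KdVB} with datum $\varphi(\cdot,y)$. We put
\[
H=g+\int_0^t\Big(\nu U_x-\delta U_{xx}-\frac{U^2}2\Big)dt',
\]
so that $H_x=U$. The flow map in (W1) is smooth and vanishes at the origin. Hence $U$ and $H$ belong to $C([0,T];H^\infty(\R^2))$.

\begin{lemma}\label{Trans}
There is a constant $C=C(g,T)$ such that
\[
\sup_{0\le t\le T}\|u(t)-U(t)\|_{L^2(\R^2)}\le|\sigma|\exp(C\nu^{-5/3}).
\]
\end{lemma}

\begin{proof}
We write $M$ for any quantity of the form $\exp(C\nu^{-5/3})$. By Proposition \ref{Mono}, $\|U(t,\cdot,y)\|_4\le C$ uniformly in $t$ and $y$. Therefore, for $f\in H^1(\R)$,
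\begin{equation}\label{form}
\Big|\int Uff_x\Big|\le C\|f\|_2^{3/4}\|f_x\|_2^{5/4}\le\frac\nu2\|f_x\|_2^2+C\nu^{-5/3}\|f\|_2^2 .
\end{equation}

We first fix $y$. The function $f=U_y$ solves $f_t+(Uf)_x+\delta f_{xxx}=\nu f_{xx}$. By \eqref{form} and Gronwall's lemma,
\[
\sup_{t\le T}\|U_y\|_2^2+\nu\int_0^T\|U_{xy}\|_2^2\,dt\le M\|\varphi_y(\cdot,y)\|_2^2 .
\]
Since $\|f^2\|_2\le\|f\|_2^{3/2}\|f_x\|_2^{1/2}$, this gives $\int_0^T\|U_y^2\|_2\,dt\le M\|\varphi_y(\cdot,y)\|_2^2$.

Next, $f=H_{yy}$ solves $f_t+Uf_x+\delta f_{xxx}=\nu f_{xx}-U_y^2$. In the same way,
\[
\sup_{t\le T}\|H_{yy}\|_2\le M\big(\|g_{yy}(\cdot,y)\|_2+\|\varphi_y(\cdot,y)\|_2^2\big).
\]
The right side is square integrable in $y$. So $\|H_{yy}(t)\|_{L^2(\R^2)}\le M$ on $[0,T]$.

Finally, $v=u-U$ vanishes at $t=0$ and solves, in the Duhamel sense,
\[
v_t+\delta v_{xxx}-\nu v_{xx}-\sigma\partial_x^{-1}v_{yy}=-\Big(Uv+\frac{v^2}2\Big)_x+\sigma H_{yy}.
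\]
The right side belongs to $C([0,T];L^2(\R^2))$, and the symbol of $\partial_x^{-1}\partial_y^2$ is purely imaginary. Hence
\[
\frac12\frac d{dt}\iint v^2+\nu\iint v_x^2=\iint Uvv_x+\sigma\iint H_{yy}\,v ,
\]
where the integrals are over $\R^2$. We apply \eqref{form} for each $y$ and conclude by Gronwall's lemma.
\end{proof}

Under the assumptions of Theorem \ref{Th3}, Lemma \ref{Trans} gives $u_n-U_n\to0$ in $C([0,T];L^2(\R^2))$.

Assume that $\delta_n/\nu_n\to0$. By Theorem \ref{Th1}, $\sup_{t\le T}\|(U_n-\bar u)(t,\cdot,y)\|_2\to0$ for each $y$. This quantity is at most $2\|\varphi(\cdot,y)\|_2$. So $U_n\to\bar u$ in $C([0,T];L^2(\R^2))$ by dominated convergence, and the same holds for $u_n$.

Conversely, assume that $u_n\to\bar u$ in this space, and that $\delta_n/\nu_n\ge c>0$ along a subsequence. After a further extraction, $U_n(\cdot,\cdot,y)\to\bar u(\cdot,\cdot,y)$ in $L^2((0,T)\times\R)$ for almost every $y$. The set of those $y$ for which the breaking time of $\varphi(\cdot,y)$ is less than $T$ is open and nonempty. For almost every $y$ in this set, we get a contradiction with Theorem \ref{Th2}(i). \hfill$\Box$

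\end{document}
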